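\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\Sym{Sym}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{A Roberts Theorem for Anonymous Additive Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We characterize the truthful ways of allocating $m$ items to $n$ players with additive valuations, for all $m$ and $n$, under two conditions: the players are treated symmetrically, and a bid never wins against a sufficiently higher one.
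  Up to ties, every such auction maximizes the welfare plus a constant which depends only on how the items are partitioned.
  Neither continuity nor independence of irrelevant alternatives is assumed.
  It follows that the combinatorial types of these auctions are the symmetric regular subdivisions of a product of simplices.
  If the values are bounded on one side, then only the VCG rule remains.
\end{abstract}

\maketitle

\section{Introduction}
A seller has to distribute $m$ items among $n$ players.
Every player has a private value for each item and adds these values over a bundle.
A deterministic allocation rule is \emph{truthful} if there are payments which make honest bidding a dominant strategy.
Which rules have this property?
For unrestricted preferences over at least three outcomes, Roberts~\cite{Roberts} proved that there are only the \emph{affine maximizers}, which maximize a weighted sum of the values plus a constant attached to the outcome.
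In an auction a player cares about her own bundle only, and the theorem fails.
For additive valuations no substitute seems to be known once there are more than two players and more than two items.

A single player experiences a truthful auction as a list of prices, one for each bundle, from which she picks her favorite.
Extending work of Vidali~\cite{Vidali}, Joswig, Klimm and Spitz~\cite{JKS} showed that the combinatorial types of such lists are the regular subdivisions of the $m$-cube.
This settles what one list may look like.
It leaves open how the lists may depend on the bids of the opponents, given that the bundles picked from $n$ separate lists must always form a partition.
That global question is our subject.

For an example with two items, fix a number $\delta$ and maximize the welfare, after adding a bonus of $\delta$ to each allocation that keeps the items together.
If there is one opponent, who bids $(1,1)$, then each item costs $1+\delta$ and the pair costs $2$.
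The values $\delta=0$ and $\delta=\pm\frac13$ give the three diagrams in \cite[Fig.~1]{JKS}.
With more players one can imagine many variations.
The lowest bidder could choose $\delta$, since she receives nothing and has no reason to lie.
Or an item could go to a third party whenever the two leading bids are close.
Such influence of a player on the bundles of others is the main obstacle to a characterization, and it is usually excluded by assumption \cite{LMN,NathSen,KV}.
We prove that it cannot occur in a large and natural class of auctions.

\subsection{Our results}
We consider truthful rules that allocate all items and are \emph{anonymous}, i.e., the names of the players do not matter.
We further require them to be \emph{coarsely efficient}: a bid for an item never wins against a sufficiently higher bid for the same item.
This holds, e.g., if the welfare is always within an additive constant of the optimum.

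Our main result is a complete characterization of these rules, for any number of players and items (Theorem~\ref{thm:main}).
Outside finitely many hyperplanes, each of them maximizes the welfare plus a function of the induced partition of the items.
These are the \emph{mixed bundling auctions} of Jehiel, Meyer-ter-Vehn and Moldovanu~\cite{JMM}.
We assume no regularity, not even measurability.
If the values range over a proper subinterval of $\RR$, as they do for goods and for scheduling, then every item must go to its highest bidder (Corollary~\ref{cor:vcg}).
For real values we obtain the multi-player counterpart of the classification in \cite{JKS}: the combinatorial types are the $\Sym(n)$-invariant regular subdivisions of a product of $m$ simplices (Corollary~\ref{cor:types}).

The proof first determines the prices when two players compete and all others are fixed.
It then shows that the constants in these prices do not depend on the fixed bids.
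Finally, an induction on the number of competitors carries the result to all generic profiles.
Rules which are not anonymous or not coarsely efficient are not covered; see Section~\ref{sec:conclusion}.

\subsection{Further related work}
For two additive players, characterizations are due to Christodoulou, Koutsoupias and Vidali~\cite{CKV} and to Dobzinski and Sundararajan~\cite{DS}.
Our Proposition~\ref{prop:duel} is a symmetric variant of their results and follows their ideas.
For arbitrarily many players the closest results concern two items.
Christodoulou and Kov\'acs~\cite{CK} treat envy-free rules, and Kov\'acs and Vidali~\cite{KV} treat rules which are decisive and strongly monotone and have continuous payments.
These hypotheses are not special cases of ours.
For richer valuations, Lavi, Mu'alem and Nisan~\cite{LMN} and Nath and Sen~\cite{NathSen} obtain affine maximizers under assumptions which include independence of irrelevant alternatives or non-bossiness.

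Ashlagi and Serizawa~\cite{AS} characterize the Vickrey auction by anonymity for identical items and unit demand.
Ashlagi, Dobzinski and Lavi~\cite{ADL} prove the Nisan--Ronen conjecture for anonymous mechanisms by determining their behavior on a special family of instances.
From these two papers we take the idea of letting one player imitate another.
The full conjecture was proved in \cite{CKK}, and its randomized version in \cite{ACKKS,Li,WXZ}; these lower bounds do not describe the mechanisms.
Okada and Mikami~\cite{OM} recently found affine maximizers to be revenue-optimal in certain settings with two players and two items.

\section{Preliminaries}

\subsection{Mechanism design}
Let $[m]$ be the set of items and $[n]$ the set of players, where $m\geq1$ and $n\geq 2$.
Values lie in a nonempty open interval $I\subseteq\RR$.
The case $I=\RR$ is the setting of \cite[\S3]{JKS}, while $I=(0,\infty)$ models goods and $I=(-\infty,0)$ models scheduling on unrelated machines.
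A \emph{type} is a vector $\eta\in I^m$ of \emph{bids}, and a \emph{profile} $\theta=(\theta_1,\dots,\theta_n)$ consists of $n$ types.
We write $\eta(S)=\sum_{j\in S}\eta_j$ and $S\pm j$ for adding or removing an item.
The set $\Omega$ of \emph{allocations} consists of the tuples $A=(A_1,\dots,A_n)$ of disjoint sets with union $[m]$.

An \emph{allocation function} $f:I^{n\times m}\to\Omega$ is truthful if and only if, for each $i$ and $\theta_{-i}$, the bundles that player $i$ can obtain have prices such that $f_i(\theta)$ maximizes value minus price \cite[Proposition~9.27]{AGT}.
Adding two such optimality conditions gives \emph{weak monotonicity}: if $\theta$ and $\theta'$ differ only in the type of $i$, who receives $S$ and $S'$, respectively, then
\begin{equation}\label{eq:wmon}
  \theta_i(S)-\theta_i(S') \ \geq \ \theta_i'(S)-\theta_i'(S') \enspace .
\end{equation}
A list of types is \emph{tie-free} if no two of them have the same bid for the same item.

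\begin{definition}
  An allocation function is \emph{anonymous} if it commutes with all permutations of the players on tie-free profiles.
  It is \emph{coarsely efficient} if for each $t\in I$ there are $t^-,t^+\in I$ such that no item is ever won by a bid $\leq t$ against a bid $\geq t^+$, or by a bid $\leq t^-$ against a bid $\geq t$.
\end{definition}

\begin{definition}
  Let $c:\Omega\to\RR$ be \emph{symmetric}, i.e., invariant under permuting the players.
  A \emph{mixed bundling rule} for $c$ always selects an allocation that maximizes
  \[
    W_c(A,\theta) \ = \ c(A)+\sum_{i\in[n]}\theta_i(A_i) \enspace .
  \]
\end{definition}

Such a rule is truthful.
Up to an additive constant, player $i$ pays for $S$ the price
\begin{equation}\label{eq:q}
  -\max\Bigl\{\, c(A)+\sum_{k\neq i}\theta_k(A_k) \Bigm| A\in\Omega,\ A_i=S \,\Bigr\} \enspace .
\end{equation}
Since $\Sym(n)$ acts freely on tie-free profiles, the selection can be made anonymous.

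\subsection{Marginal prices}
From now on let $f$ be truthful, anonymous and coarsely efficient.
Choose an increasing sequence $(t_k)_{k\in\ZZ}$ which tends to both ends of $I$, such that a bid $\leq t_k$ never wins against a bid $\geq t_{k+1}$.
Let $\lambda:I\to\RR$ be an increasing homeomorphism with $\lambda(t_k)=k/2$.
The \emph{distance} of $s,t\in I$ is $|\lambda(s)-\lambda(t)|$.
We write $s\ll_M t$ if $\lambda(t)>\lambda(s)+M$, and $\ll$ stands for $\ll_1$.

In a list of types, a player is \emph{hopeless} on an item if her bid is $\ll$ another bid for it.
She \emph{secures} the item \emph{with margin $M$} if all other bids are $\ll_M$ hers; the default margin is~$1$.
All we use about $\lambda$ is that \emph{a hopeless player never receives the item}.

Let $\hat\sigma_l$ denote the highest bid for item $l$ in a list $\sigma$, and let $j\notin S$.
A player with opponents $\sigma$ \emph{claims $S$ and tests $j$} if she bids $\gg\hat\sigma_l$ for $l\in S$ and $\ll\hat\sigma_l$ for $l\notin S+j$.
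She then receives $S$ or $S+j$, and her bid for $j$ can enforce either.
So every bundle $S$ has a finite price $p(S;\sigma)$, and we normalize $p(\emptyset;\sigma)=0$.
The \emph{marginal prices}
\[
  \partial_jp(S;\sigma) \ = \ p(S+j;\sigma)-p(S;\sigma)
\]
have the following three properties, of which the second follows from the first.
\begin{enumerate}
\item[(P1)] A player who claims $S$ and tests $j$ receives $j$ if she bids more than $\partial_jp(S;\sigma)$, and does not if she bids less.
\item[(P2)] The number $\partial_jp(S;\sigma)$ lies in $I$, at distance at most $1$ from $\hat\sigma_j$.
\item[(P3)] We have $\partial_jp(S+l;\sigma)-\partial_jp(S;\sigma)=\partial_lp(S+j;\sigma)-\partial_lp(S;\sigma)$.
\end{enumerate}
By (P1) and anonymity, the prices against a tie-free list depend neither on its order nor on the player who faces it.
Except for the profile in the next proof, \emph{all lists are tacitly tie-free}.
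Whenever we choose a bid, there is room to avoid those already present.

\begin{lemma}\label{lem:clone}
  Let $\eta$ be a type in a list $\sigma$ of length $n-1$, and suppose that it is hopeless in $\sigma$ on all items other than $j$.
  Then $p(\{j\};\sigma)\geq\eta_j$.
\end{lemma}
\begin{proof}
  Let the remaining player bid $\eta$, too.
  Both players of type $\eta$ face the prices $p(\,\cdot\,;\sigma)$, and neither can receive an item other than $j$.
  So one of them receives nothing, and this is optimal for her.
\end{proof}

\subsection{Monotone functions}
Here \emph{almost all} means all but countably many.
Consider a set of types whose $j$-th coordinates fill an open interval $H$.
A real function $\tau$ on this set is \emph{$j$-monotone} if $\eta_j<\eta'_j$ implies $\tau(\eta)\leq\tau(\eta')$, whatever the other coordinates are.
Picking one type for each value of $\eta_j$ yields a nondecreasing function $\varphi:H\to\RR$, which \emph{represents} $\tau$.
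For every type $\eta$ we have $\tau(\eta)=\varphi(\eta_j)$, provided that $\varphi$ is continuous at $\eta_j$.

Two nondecreasing functions $\varphi,\tilde\varphi:H\to\RR$ are \emph{inverse} if, for all $s\neq t$ outside a countable subset of $H$,
\[
  s>\varphi(t) \ \Rightarrow \ t\leq\tilde\varphi(s) \qquad\text{and}\qquad s<\varphi(t) \ \Rightarrow \ t\geq\tilde\varphi(s) \enspace .
\]
By contraposition this relation is symmetric.

\begin{lemma}\label{lem:inverse}
  Let $\varphi$ and $\tilde\varphi$ be inverse.
  \begin{enumerate}
  \item[(a)] If they agree at almost all points, then both are the identity.
  \item[(b)] If $\varphi(t)=t+d$ on an open interval $H'\subseteq H$, then $\tilde\varphi(s)=s-d$ on $(H'+d)\cap H$.
  \item[(c)] If both are continuous, then $\tilde\varphi(\varphi(t))=t$ whenever $\varphi(t)\in H$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  By monotonicity or continuity we may ignore countably many points.
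  For (a), suppose $\varphi(t)>t$ and pick $s\in H$ with $t<s<\varphi(t)$.
  Then $\varphi(s)\leq t<\varphi(t)$, which contradicts monotonicity.
  The case $\varphi(t)<t$ is symmetric.
  For (b) let $t$ tend to $s-d$ from either side, and for (c) let $s$ tend to $\varphi(t)$ from either side.
\end{proof}

\section{Competition of Two Players}
\label{sec:two}

In this section we single out two players $x$ and $y$.
The others are \emph{bystanders}, and $\rho$ is the list of their types.
If $n=2$, then every bid counts as $\gg\hat\rho_l$.
We split the items into disjoint sets,
\[
  [m] \ = \ \{j\}\cup S\cup U\cup R \enspace ,
\]
with $R=\emptyset$ if $n=2$.
The set $S$ is meant for $x$, the set $U$ for $y$, and $R$ for the bystanders.

\begin{proposition}\label{prop:duel}
  There is a number $d_j(S,U;\rho)$, the \emph{handicap}, such that
  \[
    \partial_jp(S;\eta,\rho) \ = \ \eta_j+d_j(S,U;\rho)
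  \]
  for all types $\eta$ with $\eta_l\gg\hat\rho_l$ for $l\in U+j$ and $\eta_l\ll\hat\rho_l$ for $l\in R$.
  Moreover, $d_j(S,U;\rho)=-d_j(U,S;\rho)$.
\end{proposition}
\begin{proof}
  We keep $R$ and $\rho$ fixed and let $j$ and $S$ vary.
  Put $H_j=\{t\in I\mid t\gg\hat\rho_j\}$.

  Let $\eta,\eta'$ be as in the statement, with $\partial_jp(S;\eta,\rho)>\partial_jp(S;\eta',\rho)$.
  Let $x$ claim $S$ against both lists and test $j$ with a bid between these prices.
  Then $y$ receives $U+j$ with type $\eta$ and $U$ with type $\eta'$, so $\eta_j\geq\eta'_j$ by \eqref{eq:wmon}.
  Hence the marginal price is $j$-monotone; let $\varphi_{S,j}:H_j\to\RR$ represent it.
  If $x$ claims $S$ and $y$ claims $U$, and both test $j$ with bids in $H_j$, then exactly one of them receives $j$.
  So $\varphi_{S,j}$ and $\varphi_{U,j}$ are inverse.

  For $l\in U$, property (P3) gives
  \[
    \varphi_{S,j}(s)-\varphi_{S+l,j}(s) \ = \ \varphi_{S,l}(t)-\varphi_{S+j,l}(t)
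  \]
  for almost all $s\in H_j$ and almost all $t\in H_l$.
  Thus both sides equal a constant $\delta$.
  It follows that, for fixed $j$, any two of the functions $\varphi_{S,j}$ differ by a constant at almost all points.
  If all these constants vanish, we are done by Lemma~\ref{lem:inverse}(a).
  Otherwise pick $S$ and $l$ with $\delta\neq0$, and put $a=\varphi_{S,j}$ and $b=\varphi_{S,l}$.
  We will show that $a$ is affine.

  Let $x$ secure $S$ and $y$ secure $U-l$, with both hopeless on $R$, and let $y$ bid $(s,t)\in H_j\times H_l$ for $j$ and $l$.
  For almost all $s$ and $t$, player $x$ can add $j$ to $S$ for the price $a(s)$, add $l$ for $b(t)$, or add both for $a(s)+b(t)-\delta$.
  What she leaves of the two items goes to $y$.
  We may assume $\delta>0$.
  Indeed, negating the bids for $l$ and regarding the absence of $l$ as an item yields a situation of the same form with $-\delta$.

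  Consider non-exceptional $s<s'$ and $t'<t$ with $s'-s<t-t'$ and $b(t)-b(t')<\delta$.
  We claim that
  \begin{equation}\label{eq:increments}
    a(s')-a(s) \ \leq \ b(t)-b(t') \enspace .
  \end{equation}
  If not, there are $\xi_j$ and $\xi_l$ with
  \[
    b(t)-\delta<\xi_l<b(t') \qquad\text{and}\qquad a(s)+b(t)-\delta<\xi_j+\xi_l<a(s')+b(t')-\delta \enspace .
  \]
  These inequalities imply $a(s)-\delta<\xi_j<a(s')$, and so $\xi_j,\xi_l\in I$ by (P2).
  With these bids, $x$ takes both items against $(s,t)$ and neither against $(s',t')$.
  So $y$ gains both items by lowering the sum of her two bids, contrary to \eqref{eq:wmon}.

  Choosing $t'$ and $t$ close to a point where $b$ is continuous, we see from \eqref{eq:increments} that $a$ has no jumps.
  The same reasoning applies with $a$ and $b$ exchanged.
  Hence both are continuous, and $a(s+h)-a(s)=b(t+h)-b(t)$ for $s,t$ in compact intervals and all small $h>0$.
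  Therefore $a$ is affine.

  So all functions $\varphi_{S,j}$ for this $j$ are affine, with a common nonnegative slope.
  By (P2) we have $\varphi_{S,j}(t)\in H_j$ for all high $t$.
  Now Lemma~\ref{lem:inverse}(c) shows that the slope is $1$ and that $\varphi_{S,j}$ and $\varphi_{U,j}$ have opposite constant terms.
\end{proof}

Proposition~\ref{prop:duel} requires $y$ to be far ahead of the bystanders on item $j$.
If $y$ and her close rivals compete for nothing else, then any lead suffices.

\begin{proposition}\label{prop:star}
  Let $n\geq3$ and $U=\emptyset$.
  Suppose that each bystander is hopeless in $\rho$ on $j$ or hopeless in $\rho$ on all of $R$.
  Then
  \[
    \partial_jp(S;\eta,\rho) \ = \ \eta_j+d_j(S,\emptyset;\rho)
  \]
  for all types $\eta$ with $\eta_j>\hat\rho_j$ and $\eta_l\ll\hat\rho_l$ for $l\in R$.
\end{proposition}
\begin{proof}
  Put $r=\hat\rho_j$ and $\delta=d_j(\emptyset,S;\rho)=-d_j(S,\emptyset;\rho)$.
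  Throughout, $x$ and $y$ bid $\ll\hat\rho_l$ for all $l\in R$.

  \emph{Step 1: two inverse functions.}
  We first show the following.
  \begin{itemize}
  \item[$(*)$] If one of $x,y$ secures $S$ and the other bids more than $r$ for $j$, then $j$ goes to $x$ or $y$.
  \end{itemize}
  Indeed, a bystander $z$ who receives $j$ is hopeless on $R$ and on $S$, so her bundle is $\{j\}$.
  Among the opponents of $z$, the second player in $(*)$ is hopeless on all items but $j$.
  By Lemma~\ref{lem:clone}, the bundle $\{j\}$ costs $z$ more than $r$, which is impossible.

  Given $(*)$, the first argument in the previous proof shows that $\partial_jp(S;\eta,\rho)$ is $j$-monotone for $\eta_j>r$.
  Next let $\eta_l\gg\hat\rho_l$ for all $l\in S$.
  Lemma~\ref{lem:clone}, applied to the bystander who bids $r$, gives $\partial_jp(\emptyset;\eta,\rho)\geq r$.
  So $(*)$ applies to every bid between two such prices, and this marginal price is $j$-monotone, too.
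  Moreover, $(*)$ yields
  \begin{equation}\label{eq:low}
    \partial_jp(\emptyset;\eta,\rho) \ = \ r \qquad\text{if } \eta_j\ll r \enspace .
  \end{equation}

  Now fix all coordinates of $\eta$ except $t=\eta_j$, with $\eta_l\gg_3\hat\rho_l$ for $l\in S$, and put
  \[
    \psi(t) \ = \ \partial_jp(S;\eta,\rho) \qquad\text{and}\qquad \chi(t) \ = \ \partial_jp(\emptyset;\eta,\rho) \enspace .
  \]
  On $H=\{t\in I\mid t>r\}$ these functions represent the two marginal prices, and they are inverse by $(*)$.
  It suffices to prove $\psi(t)=t-\delta$ on $H$.
  For $t\gg r$, Proposition~\ref{prop:duel} gives $\psi(t)=t-\delta$ and $\chi(t)=t+\delta$.

  \emph{Step 2: their difference.}
  Let $x$ have any type $\xi$ with $\xi_l\gg\hat\rho_l$ for $l\in S$ and $\xi_j\ll r$.
  By Proposition~\ref{prop:duel} and \eqref{eq:low}, the prices for $y$ have the form
  \[
    p(V;\xi,\rho) \ = \ \xi(V\cap S)+\gamma(V) \qquad\text{for } V\subseteq S+j \enspace ,
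  \]
  where $\gamma$ does not depend on $\xi$, and $\partial_j\gamma(\emptyset)=r$.
  Put $a=\partial_j\gamma(S)$, which has distance at most $1$ from $r$.
  For $V\subseteq S$ let
  \[
    v(V) \ = \ \eta(V)-\gamma(V)+\bigl(t-\partial_j\gamma(V)\bigr)_+ \enspace ,
  \]
  where $u_+=\max\{u,0\}$.
  With type $\eta$, player $y$ takes a part $V$ of $S$ which maximizes $v(V)-\xi(V)$.
  So the bundle $S'\subseteq S$ of $x$ maximizes $\xi(S')+v(S\setminus S')$.
  By (P2) and the choice of $\eta$, the types $\xi$ allow $x$ to claim any subset of $S$ and to test any further item of $S$ on both sides of its marginal price.
  Hence $p(S';\eta,\rho)=v(S)-v(S\setminus S')$.

  By definition we have
  \[
    \chi(t)-\psi(t) \ = \ p(S;\eta,\rho)-\bigl(p(S+j;\eta,\rho)-p(\{j\};\eta,\rho)\bigr) \enspace .
  \]
  The term in parentheses does not depend on $t$, by Proposition~\ref{prop:duel}, and the first term is $v(S)-v(\emptyset)$.
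  So there is a constant $C$ with
  \[
    \chi(t)-\psi(t) \ = \ C+(a-t)_+-(r-t)_+ \enspace .
  \]
  Taking $t\gg r$ shows $C=2\delta$.
  For $t\ll r$, the type $\eta$ is itself one of the types $\xi$, so the left side is $r-a$.
  This shows $a=r-\delta$.
  Altogether, for $t\in H$,
  \[
    e(t) \ := \ \psi(t)-(t-\delta) \ = \ \chi(t)-\max\{t+\delta,r\} \enspace .
  \]

  \emph{Step 3: the error $e$ vanishes.}
  If $\delta=0$, then $\psi=\chi$ on $H$, and Lemma~\ref{lem:inverse}(a) applies.
  Otherwise $\sup I=\infty$, since $t\pm\delta\in I$ for all $t\gg r$.
  Suppose that $e$ vanishes on $(t^*,\infty)$, where $t^*\geq r$; this is true for large $t^*$.
  If $\delta>0$, then Lemma~\ref{lem:inverse}(b) for $\psi$ gives $\chi(s)=s+\delta$ for $s>\max\{t^*-\delta,r\}$.
  If $\delta<0$, then $\chi(s)=s+\delta$ for $s>\max\{t^*,r-\delta\}$, and the same lemma gives $\psi(t)=t-\delta$ for $t>\max\{t^*+\delta,r\}$.
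  In both cases we can replace $t^*$ by $\max\{t^*-|\delta|,r\}$, and after finitely many steps $t^*=r$.
\end{proof}

So far the handicaps may be arbitrary functions of $\rho$.
We now show that bystanders cannot choose them.

\begin{proposition}\label{prop:bystanders}
  Suppose that every item of $R$ is secured in $\rho$, and let $\Pi$ be the partition of $R$ into the sets secured by the individual bystanders.
  Then $d_j(S,U;\rho)$ depends on $\rho$ only through $\Pi$.
\end{proposition}
\begin{proof}
  Let $n\geq3$.
  Call a bystander an \emph{owner} if she secures an item of $R$, and \emph{idle} otherwise.
  We use induction on the number of owners, for all $j,S,U$ at once.
  Let $\rho$ and $\rho'$ both yield $\Pi$.
  By anonymity we may assume that the same players own the same blocks.

  \emph{Step 1: owners.}
  Suppose that $\rho$ and $\rho'$ differ only in the type of the owner $w$ of a block $B$.
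  Let $\eta$ be $\gg$ all bids in both lists on $U+j$, and $\ll$ all of them elsewhere.
  Add the items of $B$ to $S$ one at a time.
  By Proposition~\ref{prop:duel} and (P3),
  \[
    d_j(S\cup B,U;\rho)-d_j(S,U;\rho) \ = \ \partial_jp(S\cup B;\eta,\rho)-\partial_jp(S;\eta,\rho)
  \]
  is a sum of terms $\partial_lp(S'+j;\eta,\rho)-\partial_lp(S';\eta,\rho)$ with $l\in B$ and $S\subseteq S'\subseteq (S\cup B)-l$.
  Proposition~\ref{prop:duel} applies to both marginal prices in such a term, now with $w$ in the role of $y$.
  The bid of $w$ for $l$ cancels, so the term does not depend on the type of $w$.
  By induction, neither does $d_j(S\cup B,U;\rho)$.
  Hence $d_j(S,U;\rho)=d_j(S,U;\rho')$.

  \emph{Step 2: a leading idle player.}
  Split $S\cup U$ into disjoint sets $\{l\}$, $V$ and $V'$, and put
  \[
    D(\rho) \ = \ d_j(V+l,V';\rho)-d_j(V,V'+l;\rho) \enspace .
  \]
  One can pass from $(S,U)$ to $(U,S)$ by moving one item at a time.
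  So $2d_j(S,U;\rho)$ is a signed sum of such differences, and it suffices to prove $D(\rho)=D(\rho')$.
  By (P3), exchanging the roles of $j$ and $l$ does not change $D$.

  The idle players will use only finitely many types, fixed in Step~3.
  By Step~1 we may assume that each owner has the same type in $\rho$ and $\rho'$, and that it is $\gg$ all those types on her block and $\ll$ all of them elsewhere.
  Let $\eta$ be $\gg$ all bids of bystanders on $V'+j$, and $\ll$ all of them elsewhere.
  Proposition~\ref{prop:duel} and (P3) give
  \[
    E(V,V') \ := \ d_j(V+l,V';\rho)-d_j(V,V';\rho) \ = \ \partial_lp(V+j;\eta,\rho)-\partial_lp(V;\eta,\rho) \enspace .
  \]
  Let $z$ be the idle player who \emph{leads} on $l$, i.e., who has the highest bid for $l$ in $\rho$.
  Let $\sigma$ arise from $\rho$ by replacing her type with $\eta$.
  If there are further idle players, they are hopeless in $\sigma$ outside $V+l$, and everybody else in $\sigma$ is hopeless on $l$.
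  So Proposition~\ref{prop:star} applies to both marginal prices, with $z$ in the role of $y$.
  If $z$ is the only idle player, Proposition~\ref{prop:duel} applies instead.
  Either way,
  \[
    E(V,V') \ = \ d_l(V+j,\emptyset;\sigma)-d_l(V,\emptyset;\sigma) \enspace ,
  \]
  which does not involve the type of $z$.
  The antisymmetry of the handicaps gives $D=E(V,V')+E(V',V)$.
  Hence $D$ is unchanged if an idle player alters her type and leads on $l$ both before and after.
  By symmetry, the same holds for $j$.

  \emph{Step 3: all idle players.}
  Let there be $h$ idle players.
  Choose types $\zeta_1,\dots,\zeta_h$ whose bids for $l$ are below, and whose bids for $j$ are above, those of all idle players in $\rho$ and $\rho'$.
  Let their bids for $j$ increase with the index.
  Let $\zeta_0$ exceed all these types on both items.
  Go through the idle players of $\rho$ by decreasing bid for $l$.
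  When it is her turn, the $k$-th of them leads on $l$.
  By Step~2 she can move to $\zeta_0$, and from there to $\zeta_k$, without changing $D$.
  The same procedure turns $\rho'$ into a permutation of the same list.
  Thus $D(\rho)=D(\rho')$.
\end{proof}

\section{Characterization of Anonymous Mechanisms}

We first assemble the handicaps into a candidate for $c$.
Let the allocation $A'$ arise from $A$ by moving item $j$ from player $y$ to player $x$.
By Proposition~\ref{prop:bystanders} we may define
\[
  d(A,A') \ = \ d_j(A_x,A_y-j;\rho) \enspace ,
\]
where $\rho$ is any list in which each bystander $k$ secures $A_k$.
This function is antisymmetric, and it is invariant under permuting the players.
The pairs $\{A,A'\}$ are the edges of the product of simplices $(\Delta_{n-1})^m$, whose vertex set is $\Omega$.

\begin{proposition}\label{prop:potential}
  There is a symmetric $c:\Omega\to\RR$ with $d(A,A')=c(A)-c(A')$ for all edges.
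  No maximizer of $W_c(\,\cdot\,,\theta)$ gives an item to a hopeless player.
  If $I\neq\RR$, then $c$ is constant.
\end{proposition}
\begin{proof}
  For the existence of $c$ we need that $d$ sums to zero around each $2$-face of $(\Delta_{n-1})^m$.
  These faces are triangles, where one item moves among three players, and squares, where each of two items moves between two players.

  Consider a square in which both moves involve a common player $x$, and let $A$ be the vertex where $x$ has neither item.
  Let each opponent $k$ of $x$ secure $A_k$ among the opponents.
  Then Proposition~\ref{prop:duel} gives the four marginal prices of $x$ along the square, and the sum vanishes by (P3).

  Next consider a triangle on the players $x,y,z$.
  Moving another item between two of them sweeps out a prism, whose three squares are of the kind just treated.
  So the sum around the triangle does not change, and we may assume that $y$ and $z$ have no other items.
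  Then the edge between $y$ and $z$ contributes $d_j(\emptyset,\emptyset;\rho)=0$, and the other two edges cancel by symmetry.

  Finally, let one item move between $x$ and $y$ and another between $z$ and $w$, for four distinct players.
  This square lies in a prism over a triangle on $x,y,z$.
  In the other two squares of the prism both moves involve $z$.
  So this sum vanishes, too, and $c$ exists.
  For a permutation $\pi$ of the players, the function $c\circ\pi-c$ is constant and sums to zero over $\Omega$.
  Hence $c$ is symmetric.

  Given $t\in I$, we can choose $\rho$ in the definition of $d(A,A')$ with $t\gg\hat\rho_j$.
  By (P2), the number $t+d(A,A')$ lies in $I$, at distance at most $1$ from $t$.
  If $A$ maximizes $W_c$, then $\theta_{x,j}\leq\theta_{y,j}+d(A,A')$, and so $\theta_{y,j}\ll\theta_{x,j}$ is impossible.
  Moreover, $I$ is invariant under the translations by $\pm d(A,A')$.
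  This forces $d=0$ unless $I=\RR$.
\end{proof}

Let $g$ be an anonymous mixed bundling rule for $c$, let $q$ denote its prices, and put $\eps=p-q$.
By Proposition~\ref{prop:potential}, Section~\ref{sec:two} applies to $g$ with the same $\lambda$, and $g$ has the same handicaps $d(A,A')$ as $f$.
Thus we know the following.
\begin{itemize}
\item[(E)] In the situations of Propositions~\ref{prop:duel} and~\ref{prop:star} we have $\partial_j\eps(S;\eta,\rho)=0$, provided that every item of $R$ is secured in $\rho$.
\end{itemize}

Call a profile $\theta$ \emph{generic} if it is tie-free and the numbers $W_c(A,\theta)$ are pairwise distinct.
This excludes finitely many hyperplanes.
By \eqref{eq:q}, distinct bundles then give a player distinct utilities at the prices $q$.
If we change some bids of a generic profile within an open set, we can keep it generic, and we always do so.

Let $X\subseteq[n]$ with $|X|\geq2$, and let $\emptyset\neq T\subseteq[m]$.
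A generic profile is an \emph{$(X,T)$-contest with margin $M$} if two conditions hold.
First, every item outside $T$ is secured with margin $M$.
Second, on each item of $T$, the bid of each \emph{member} of $X$ is $\gg_M$ the bid of each non-member.
We write $B_i$ for the set of items outside $T$ which player $i$ secures.

\begin{proposition}\label{prop:contest}
  For all $X$ and $T$ there is an $M\geq1$ with the following property.
  In every $(X,T)$-contest $\theta$ with margin $M$, and for every $i\in X$, the number $\eps(B_i\cup S;\theta_{-i})$ is the same for all $S\subseteq T$.
\end{proposition}
\begin{proof}
  We use induction on $|X|+|T|$.
  For $|X|=2$ the claim is a case of (E), with $M=1$.
  Let $|X|\geq3$, let $M_0$ work for all smaller cases, and put $M=M_0+6$.
  All contests below have margin at least $M_0$.

  If $|T|\geq2$, a member $i$ can secure any $j\in T$ by raising her bid.
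  This yields an $(X,T-j)$-contest with the same $\theta_{-i}$.
  So $\eps(B_i\cup S;\theta_{-i})$ is the same for all \emph{nonempty} $S\subseteq T$, which is trivial for $|T|=1$.
  It remains to prove that the \emph{surcharge}
  \[
    \phi_i \ = \ \eps(B_i\cup T;\theta_{-i})-\eps(B_i;\theta_{-i})
  \]
  vanishes.

  \emph{Step 1: takeovers.}
  Consider a contest with margin at least $M_0+1$, distinct members $x,y$ and an item $l\in B_y$.
  We claim that $\phi_x$ does not change if $x$ raises her bid and secures $l$.
  By (E) we have $\partial_l\eps(B_x\cup T;\theta_{-x})=0$, so we must show $\partial_l\eps(B_x;\theta_{-x})=0$.

  Suppose not.
  Let $x$ bid $\ll_{M_0}$ everybody else on $T$, and let her bid for $l$ lie strictly between $\partial_lp(B_x;\theta_{-x})$ and $\partial_lq(B_x;\theta_{-x})$.
  In the new profile $\theta'$, one of $f,g$ gives $l$ to $x$ and the other gives it to $y$.
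  By (P2), the new bid for $l$ is $\gg_{M_0}$ those of all players other than $x$ and $y$.

  Now consider the prices for $y$.
  If $y$ bids very high or very low for $l$, we obtain an $(X\setminus\{x\},T)$-contest with margin $M_0$.
  By induction, $\eps(\,\cdot\,;\theta'_{-y})$ is constant on the bundles $B_y\cup S$ with $S\subseteq T$, and also on the bundles $(B_y-l)\cup S$.
  The two constants agree, because $\partial_l\eps((B_y-l)\cup T;\theta'_{-y})=0$ by (E).
  These are all bundles that $y$ can receive at $\theta'$, under $f$ or $g$.
  Hence $f_y(\theta')=g_y(\theta')$, a contradiction.

  Repeating this, $x$ can \emph{take over} the sets $B_y$ of all other members, keeping both $\phi_x$ and the margin.

  \emph{Step 2: one contested item.}
  Let $T=\{j\}$, and let the member $i$ take over.
  Let $y$ be the highest bidder for $j$ among the other members.
  The items outside $B_i+j$ are secured by non-members, so all members are hopeless on them.
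  Since $|X|\geq3$, the non-members are hopeless on $j$ even without $i$ and $y$.
  This is the situation of Proposition~\ref{prop:star}, and $\phi_i=0$ by (E).

  \emph{Step 3: several contested items.}
  Let $|T|\geq2$.
  For a member $k$, the prices $p$ and $q$ induce the same strict ranking of the bundles $B_k\cup S$ with $S\neq\emptyset$.
  So if $f_k(\theta)\neq g_k(\theta)$, then
  \begin{equation}\label{eq:signs}
    \text{either}\quad f_k(\theta)=B_k \text{ and } \phi_k>0 \enspace , \qquad\text{or}\quad g_k(\theta)=B_k \text{ and } \phi_k<0 \enspace .
  \end{equation}
  A member $i$ with $\phi_i\neq0$ can \emph{probe} an item $j\in T$ as follows.
  On each item of $T-j$ she bids below the lowest other member, at a distance strictly between $1$ and $2$.
  For $j$ she bids strictly between $\partial_jp(B_i;\theta_{-i})$ and $\partial_jq(B_i;\theta_{-i})$, which differ by $\phi_i$.
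  The margin drops by at most $2$.
  If $\phi_i>0$, then $g$ gives $B_i+j$ to $i$, while $f$ gives $j$ to another member $k$.
  By \eqref{eq:signs} we then have $\phi_k<0$ and $g_k(\theta)=B_k$.
  If $\phi_i<0$, then $f$ gives $j$ to $i$, and the member who receives $j$ under $g$ has a positive surcharge.

  Suppose that some surcharge is nonzero, and fix distinct $j,l\in T$.
  After at most one probe there is a member $x$ with $\phi_x<0$.
  Let $x$ take over, so that $B_k=\emptyset$ for all other members, and then let her probe $l$.
  This produces a member $y\neq x$ with $\phi_y>0$.
  Let $y$ probe $j$, and call the resulting profile $\theta$.
  Then $g_y(\theta)=\{j\}$, while $f$ gives $j$ to a member $z\neq y$ with $\phi_z<0$.

  We have $z\neq x$, because the bid of $x$ for $j$ is still $\ll$ that of a third member.
  Hence $B_z=g_z(\theta)=\emptyset$.
  Among the opponents of $z$, player $y$ is hopeless on $T-j$ because of $x$, and she is hopeless outside $T$.
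  So Lemma~\ref{lem:clone} gives $p(\{j\};\theta_{-z})\geq\theta_{y,j}$.
  On the other hand, exchanging the bundles of $y$ and $z$ in $g(\theta)$ does not change $c$.
  By \eqref{eq:q} this gives $q(\{j\};\theta_{-z})\leq\theta_{y,j}$.
  Thus $\phi_z\geq0$, a contradiction.
\end{proof}

We have arrived at our main result.

\begin{theorem}\label{thm:main}
  Let $n\geq2$ and $m\geq1$, and let $f:I^{n\times m}\to\Omega$ be truthful, anonymous and coarsely efficient.
  Then there is a symmetric function $c:\Omega\to\RR$ such that, for all $\theta$ outside finitely many hyperplanes, $f(\theta)$ is the unique maximizer of
  \[
    c(A)+\sum_{i\in[n]}\theta_i(A_i) \enspace .
  \]
  If $I\neq\RR$, then $c$ is constant.
  If $I=\RR$, then every symmetric $c$ occurs.
\end{theorem}
\begin{proof}
  Take $c$ from Proposition~\ref{prop:potential}.
  Every generic profile is an $([n],[m])$-contest with any margin.
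  By Proposition~\ref{prop:contest}, each player faces the same prices under $f$ and $g$, and her optimal bundle is unique.
  So $f(\theta)=g(\theta)$.
  Conversely, under a mixed bundling rule no winning bid is more than $\max c-\min c$ below another bid.
  For $I=\RR$ this implies coarse efficiency.
\end{proof}

\begin{corollary}\label{cor:vcg}
  Let the values be positive, or let them be negative as in scheduling.
  Suppose that under a truthful and anonymous allocation function the winning bid for each item is always within a fixed factor of the best bid.
  Then, outside finitely many hyperplanes, every item goes to its best bidder, as in the VCG mechanism.
\end{corollary}

\begin{remark}
  None of the hypotheses can simply be dropped.
  Without anonymity, one may apply arbitrary increasing bijections to the individual bids before comparing them.
  Without coarse efficiency, one may always sell all items as one bundle.
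  If items may stay unsold, then the prices $\sum_{j\in S}(\hat\sigma_j+2)+h(S;\sigma)$ lead to disjoint bundles for every function $h$ with values in $[0,1]$.
  The exceptional hyperplanes are needed, too.
  For one item and three players, let the highest bid win, except that for $\theta_1=\theta_2$ the third player wins as soon as $\theta_3>\theta_1-1$.
  On $I=\RR$ this rule satisfies all our hypotheses.
\end{remark}

\section{Combinatorial Types of Anonymous Mechanisms}

Let $I=\RR$, and let the \emph{difference set} $Q_A$ be the closure of the interior of $f^{-1}(A)$.
Taking the interior first discards the effect of the exceptional hyperplanes.
As in \cite{JKS}, the \emph{indifference complex} consists of the sets of allocations whose difference sets have a common point.
Recall that the cells of the \emph{regular subdivision} of a polytope, for a height function on its vertices, are spanned by the vertex sets which maximize the height plus some linear function.

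\begin{corollary}\label{cor:types}
  A simplicial complex on $\Omega$ is the indifference complex of a truthful, anonymous and coarsely efficient allocation function if and only if its facets are the vertex sets of the maximal cells of a $\Sym(n)$-invariant regular subdivision of $(\Delta_{n-1})^m$.
\end{corollary}
\begin{proof}
  Each $A$ is a vertex of $(\Delta_{n-1})^m$, so the profiles where it maximizes $W_c$ form a full-dimensional polyhedron.
  By Theorem~\ref{thm:main} this polyhedron is $Q_A$.
  Hence difference sets meet exactly if their allocations lie in a common cell for the heights $c$.
  Conversely, the height functions which induce a given regular subdivision form a convex set.
  If the subdivision is invariant, then averaging over $\Sym(n)$ yields a symmetric one.
\end{proof}

\begin{remark}
  If $n>m$, this rigidity is invisible in any single price list.
  Let $m$ opponents each secure one item by a large margin.
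  Up to an affine function, the price of $S$ is then the negative of the value of $c$ on the partition into $S$ and singletons.
  These values agree for $|S|\leq1$ and are arbitrary otherwise.
  So every regular subdivision of the $m$-cube occurs, i.e., every one-player type from \cite{JKS}.
\end{remark}

\section{Conclusion}
\label{sec:conclusion}

An anonymous and coarsely efficient truthful auction is determined, up to ties, by one number for each partition of the items into at most $n$ blocks.
On generic profiles, continuity of the prices and non-bossiness are therefore consequences rather than assumptions.

Our proof uses coarse efficiency for each item separately.
A finite approximation ratio for the makespan does not directly provide this, since it says little about small jobs in the presence of large ones.

\begin{question}
  Does Theorem~\ref{thm:main} hold for $I=\RR$ without coarse efficiency, if $c$ may take the value $-\infty$?
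  Is VCG the only anonymous truthful scheduling rule with a finite approximation ratio?
\end{question}

Without anonymity the problem remains open.
The non-anonymous examples above treat the items separately, so they are degenerate in the sense of \cite{JKS}.

\begin{question}
  Suppose that a truthful allocation function is coarsely efficient, and that its price lists induce triangulations of the cube for all opponents' types outside a null set.
  Must it be an affine maximizer up to ties?
\end{question}

\end{document}
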